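\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[equation]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\m}{\mathfrak{m}}
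\newcommand{\g}{\mathfrak{g}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\uL}{\underline{\mathscr{L}}}
\newcommand{\oL}{\overline{L}}
\newcommand{\oG}{\overline{G}}

\begin{document}

\title{Drinfeld space and higher $\mathscr{L}$-invariants for $\mathrm{GL}_n(\mathbb{Q}_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho$ be an automorphic Galois representation for a definite unitary group of rank $n$ over $\Q$. Suppose that its restriction $\rho_p$ at a split place above $p$ is semi-stable, non-critical, and satisfies $N^{n-1}\neq0$. We construct finite length locally analytic representations $\Sigma(\lambda,\uL)$ of $\GL_n(\Q_p)$ with $n(n-1)/2$ parameters $\uL$. We prove that $\Sigma(\lambda,\uL)$ occurs in the $\rho$-eigenspace of completed cohomology exactly when $\uL$ is the tuple of Fontaine--Mazur invariants of $\rho_p$. The eigenspace therefore contains a finite length representation which depends only on $\rho_p$ and determines it. The rank, the prime $p$, the weight and the residual representation are arbitrary. For a critical Hodge filtration we still recover its first and last steps. For $n=3$ we remove two hypotheses from a theorem of Qian, and show that his three invariants are equivalent to the Hodge filtration.
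\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, an integer $n\geq2$, and an imaginary quadratic field $F$ in which $p=w\overline w$ splits. Let $G_{/\Q}$ be the unitary group of a definite hermitian form of rank $n$ over $F$. The place $w$ identifies $G(\Q_p)$ with $\GL_n(\Q_p)$. For a finite extension $E/\Q_p$ and a tame level $U^p$, let $\widehat S(U^p,E)$ be the space of continuous $E$-valued functions on $G(\Q)\backslash G(\A^\infty)/U^p$. It carries an action of the Hecke algebra $\mathbb T$ of the split places where $U^p$ is maximal.

Let $\rho:\mathrm{Gal}(\overline F/F)\to\GL_n(E)$ be continuous, and let $\rho_p$ be its restriction at $w$. We use the normalizations of \cite{Qi19}; the cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$. Consider the following conditions.
\begin{enumerate}
\item[(i)] $\rho$ is absolutely irreducible and unramified at the places used in $\mathbb T$. It then defines a maximal ideal $\m_\rho\subset\mathbb T$.
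\item[(ii)] $\Pi(\rho):=\widehat S(U^p,E)[\m_\rho]^{\an}$ has non-zero locally algebraic vectors.
\item[(iii)] $\rho_p$ is semi-stable with Hodge--Tate weights $k_1>\dots>k_n$, and $N^{n-1}\neq0$.
\end{enumerate}
By classical local-global compatibility \cite{Sh14,Ca14}, the locally algebraic vectors are then a sum of copies of $\oL(\lambda)\otimes\St_n\otimes\eta$. Here $\oL(\lambda)$ is algebraic of highest weight $\lambda=(k_i-n+i)_i$, $\St_n$ is the smooth Steinberg representation, and $\eta=(\mathrm{ur}(\alpha)\varepsilon^{n-1})\circ\det$, where $\alpha\in E^\times$ encodes the Weil--Deligne representation of $\rho_p$.

The rest of $\rho_p$ is its Hodge filtration. The space $D:=D_{\rm st}(\rho_p^\vee)$ has a basis $f_1,\dots,f_n$ of $\varphi$-eigenvectors with $Nf_i=f_{i-1}$ and $f_0=0$, unique up to a common scalar. We renumber the Hodge filtration so that $\Fil^q\subset D$ has codimension $q$. The last condition is:
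\begin{enumerate}
\item[(iv)] $\rho_p$ is non-critical, that is, $\Fil^q\cap\ker N^q=0$ for all $q$.
\end{enumerate}
Under (iv), the \emph{Fontaine--Mazur invariants} $\uL(\rho_p)=(\LL_{i,m})_{1\leq i<m\leq n}$ are defined by
\[
\Fil^{m-1}\cap\ker N^m=E\Big(f_m+\sum_{i<m}\LL_{i,m}f_i\Big).
\]
Together with $\lambda$ and $\alpha$ they classify $\rho_p$.

\begin{theo}\label{thm:A}
For each dominant $\lambda$ and each $\uL\in E^{n(n-1)/2}$ there is an admissible locally analytic representation $\Sigma(\lambda,\uL)$ of $\GL_n(\Q_p)$, independent of all global data, with the following properties.

\textup{(a)} It has finite length and Orlik--Strauch constituents. Its socle is $\oL(\lambda)\otimes\St_n$, which occurs only once.

\textup{(b)} If $\rho$ satisfies \textup{(i)--(iv)}, there is a non-zero map $\Sigma(\lambda,\uL)\otimes\eta\to\Pi(\rho)$ if and only if $\uL=\uL(\rho_p)$. In that case restriction is an isomorphism
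\[
\Hom_{\GL_n(\Q_p)}\big(\Sigma(\lambda,\uL)\otimes\eta,\ \Pi(\rho)\big)\xrightarrow{\ \sim\ }\Hom_{\GL_n(\Q_p)}\big(\oL(\lambda)\otimes\St_n\otimes\eta,\ \Pi(\rho)\big).
\]
\end{theo}

In particular every such non-zero map is injective, and its image is a subrepresentation of $\Pi(\rho)$ which depends only on $\rho_p$ and determines $\rho_p$.

\subsection{Critical filtrations and the case of $\GL_3(\Q_p)$}
One of the pieces of $\Sigma(\lambda,\uL)$ makes sense for any Hodge filtration. To a non-zero $e=\sum a_if_i$ we attach a finite length representation $\Sigma_n(\lambda,e)$ containing $\oL(\lambda)\otimes\St_n$. It depends only on $\lambda$ and $(a_1:\dots:a_n)$.

\begin{theo}\label{thm:B}
Assume \textup{(i)--(iii)}. If $e\in\Fil^{n-1}$, every map $\oL(\lambda)\otimes\St_n\otimes\eta\to\Pi(\rho)$ extends uniquely to $\Sigma_n(\lambda,e)\otimes\eta$. Otherwise there is no non-zero map $\Sigma_n(\lambda,e)\otimes\eta\to\Pi(\rho)$. The representation $\Pi(\rho)$ determines both $\Fil^{n-1}$ and $\Fil^1$. For $n\leq3$ it determines $\rho_p$.
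\end{theo}

For $n=3$, Qian \cite{Qi19} uses the $p$-adic dilogarithm to construct representations $\Sigma^{\min,+}(\lambda,\LL_1,\LL_2,\LL_3)$. Building on Breuil \cite{Bre19}, he shows that exactly one of them occurs in $\Pi(\rho)$. Besides (i)--(iv), he assumes that $p\geq5$ and that a single automorphic representation contributes. He does not relate the triple to $\rho_p$.

\begin{coro}\label{cor:C}
Let $n=3$ and assume \textup{(i)--(iv)}. There is a unique triple such that $\Sigma^{\min,+}(\lambda,\LL_1,\LL_2,\LL_3)\otimes\eta$ has a non-zero map to $\Pi(\rho)$. Every map $\oL(\lambda)\otimes\St_3\otimes\eta\to\Pi(\rho)$ extends uniquely to this representation. For given $\lambda$, the triple depends only on $\uL(\rho_p)$ and determines it.
\end{coro}

\begin{rema}
For $n\geq4$ and a critical filtration, we do not recover the middle steps $\Fil^2,\dots,\Fil^{n-2}$. Also, our coordinates $\uL$ are normalized by Hyodo--Kato theory, and we do not express them by polylogarithm cocycles.
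\end{rema}

\subsection{Earlier work}
Breuil and Ding \cite{BD20} prove that a finite length subrepresentation depends only on $\rho_p$ and determines it when $n=3$ and the weights are consecutive, under further assumptions on the residual representation. They study other weights in \cite{BD23}, where they observe that $n\geq4$ probably needs new methods. For general $n$, Ding \cite{Di19} treats the $n-1$ simple invariants $\LL_{m-1,m}$, and He \cite{He26} has partial results on the Hodge parameters of more general semi-stable representations. The crystalline analogue of Theorem~\ref{thm:A} is in \cite{BD25}. In the Steinberg case, the existence of a representation with the property in Theorem~\ref{thm:A}(b) is raised as a question in \cite[\S1.2]{Qi25}.

Our main local input is the explicit section of the de Rham complex of Drinfeld space due to Breuil and Qian \cite{BQ24}. That this complex should encode the higher invariants is an idea of Schraen \cite{Schr11}, developed for all $n$ in \cite{Qi25}. Qian suggests there that the representations of \cite{BQ24} should lead to an answer to the question. We define automorphic invariants by cup products in the cohomology of $p$-arithmetic groups, following Spiess and Gehrmann \cite{Ge21}. The use of $p$-adic uniformization to study $\LL$-invariants goes back to Teitelbaum and Iovita--Spiess \cite{IS03}; see \cite{BdS16} in higher dimension. Parabolic induction from Levi subgroups is used for a similar purpose in \cite{Di19,BD20}.

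\subsection{Sketch of content}
Section~\ref{s:prelim} collects vanishing results. Section~\ref{s:local} attaches to the Drinfeld space of $\GL_m$ an $m$-dimensional vector space $\DD_m$, and to each $e\in\DD_m$ a representation $\Sigma_m(e)$. Section~\ref{s:arith} describes the maps from these representations to completed cohomology by a cup product. Section~\ref{s:hodge} identifies $\DD_n$ with $D$, in a way that involves no global choice, and relates the cup product to the Hodge filtration. The three results above are proved in Section~\ref{s:lg}.

\section{Preliminary}\label{s:prelim}

\subsection{Some notation}
Put $G_m=\GL_m(\Q_p)$ and $\oG_m=\mathrm{PGL}_m(\Q_p)$. Standard parabolic subgroups contain the lower triangular Borel subgroup $B$. We write $\Ind$ for locally analytic induction and $i$ for smooth induction, both unnormalized, and $V'$ for the strong dual. For $I\subset\{1,\dots,m-1\}$ let $v_I$ be the smooth generalized Steinberg representation. Thus $v_\emptyset=\St_m$ and $v_{[1,m-1]}=1$.

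For an algebraic character $\mu$ and an unramified character $\chi$ of the diagonal torus, put $I(\mu,\chi)=\Ind_B^{G_m}(\mu\chi)$. Let $\mathcal C_m$ be the category of finite length admissible locally analytic representations whose constituents occur in some $I(\sigma\cdot0,\chi)$ with $\sigma\in S_m$. By \cite{OS15} its simple objects are the $\mathcal F_P^{G_m}(M,\pi)$, with $M$ simple in the principal block of $\mathcal O$, $P$ maximal for $M$, and $\pi$ a constituent of an unramified principal series of the Levi factor. We call such an object \emph{negligible} if $P\neq G_m$ and $\pi$ has non-trivial central character.

For $V\in\mathcal C_n$, let $T_\lambda V$ be the direct summand of $V\otimes\oL(\lambda)$ with the generalized infinitesimal character of $\oL(\lambda)$. By \cite{JLS}, $T_\lambda$ is an exact equivalence onto the analogous category of weight $\lambda$. It sends $v_I$ to $v_I\otimes\oL(\lambda)$, and $I(\sigma\cdot0,\chi)$ to $I(\sigma\cdot\lambda,\chi)$.

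\subsection{Formal properties}

\begin{lemm}\label{l:dev}
Let $\Phi^\bullet$ be a covariant or contravariant cohomological functor on $\mathcal C_m$, or on its objects with trivial central character. Suppose it vanishes outside a bounded range of degrees.

\textup{(a)} If it kills all $I(\sigma\cdot0,\chi)$ with $\chi\neq1$, it kills all negligible objects.

\textup{(b)} If it kills all $I(\sigma\cdot0,\chi)$ with $\sigma\neq1$, it kills all objects with no smooth constituent.
\end{lemm}
\begin{proof}
(a) Fix $P$, $M$, and a character $\zeta\neq1$ of the center of the Levi factor. Verma modules generate the bounded derived category of the block, so $\Phi^\bullet$ kills $\mathcal F_B^{G_m}(M,\chi)=\mathcal F_P^{G_m}(M,i(\chi))$ for $\chi\neq1$. Each $\pi$ with central character $\zeta$ embeds in a principal series $i(\chi)$ of the Levi factor with the same central character. Hence $\Phi^\bullet(\mathcal F_P^{G_m}(M,\pi))$ is a shift by one of $\Phi^\bullet(\mathcal F_P^{G_m}(M,i(\chi)/\pi))$, in a direction independent of $\pi$. So, as $\pi$ varies, there can be no extreme non-vanishing degree.

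(b) Argue in the same way. A non-smooth simple object embeds in some $I(\sigma\cdot0,\chi)$ with $\sigma\neq1$, and the latter has no smooth constituent.
\end{proof}

By \cite{Or05,Dat06}, the smooth group $\Ext^j_{\sm,\oG_m}(v_I,v_J)$ is a line if $j=|I\cup J|-|I\cap J|$, and is zero otherwise. For $I\supset J\supset K$, the product of the generators for $(I,J)$ and $(J,K)$ is non-zero. For $G_m$ one tensors with the exterior algebra on $\val\circ\det$.

For a representation $V$ of $\oG_m$, or a bounded complex of them, $H^j(V)$ denotes the cohomology of $\oG_m$ computed with locally analytic cochains. It satisfies Shapiro's lemma. With $\g=\mathrm{Lie}\,\oG_m$ there is a spectral sequence \cite{CW74,RR}
\begin{equation}\label{e:vE}
H^a_{\sm}(\oG_m,H^b(\g,V))\Longrightarrow H^{a+b}(V).
\end{equation}
Put $d_I=m-1-|I|$. Since $H^1(\g,E)=H^2(\g,E)=0$, we get
\begin{equation}\label{e:sm}
\dim H^{d_I}(v_I)=1,\qquad H^j(v_I)=0\quad\text{for } j<d_I\text{ and for }j=d_I+1.
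\end{equation}
Fix a generator $u=u_m$ of $H^{m-1}(\St_m)$.

We write $\Ext^j(V,\St_m)$ for the $\Ext$-group of the duals over the distribution algebra of $\oG_m$. For $j=1$ it classifies admissible extensions \cite[Lemme 2.1.1]{Bre19}. By \cite[\S3]{ST05} there is a spectral sequence
\begin{equation}\label{e:ST}
\Ext^a_{\sm,\oG_m}(H_b(\g,V),\St_m)\Longrightarrow\Ext^{a+b}(V,\St_m).
\end{equation}
Call a representation of $\oG_m$ in $\mathcal C_m$ \emph{elementary} if each constituent is negligible or of the form $v_{\{b\}}$.

\begin{lemm}\label{l:elem}
The functor $H^{m-2}$ is exact on elementary representations. For elementary $W$, taking connecting maps gives an isomorphism
\[
\Ext^1(W,\St_m)\xrightarrow{\sim}\Hom_E(H^{m-2}(W),Eu).
\]
\end{lemm}
\begin{proof}
The $\g$-cohomology of $I(\sigma\cdot0,\chi)$ is $i(\chi)\otimes H^\bullet(\mathfrak b,\sigma\cdot0)$, with trivial action on the second factor. By Poincar\'e duality the $\g$-homology is also a sum of copies of $i(\chi)$. If $\chi\neq1$, Frobenius reciprocity gives $H^\bullet_{\sm}(\oG_m,i(\chi))=0$, and second adjunction gives $\Ext^\bullet_{\sm}(i(\chi),\St_m)=0$. So $H^\bullet$ and $\Ext^\bullet(-,\St_m)$ kill negligible objects, by Lemma~\ref{l:dev}.

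On $v_{\{b\}}$ the functors $H^{m-3}$, $H^{m-1}$, $\Hom(-,\St_m)$ and $\Ext^2(-,\St_m)$ vanish, by \eqref{e:sm} and \eqref{e:ST}. Both sides of the asserted isomorphism are therefore exact in $W$. For $W=v_{\{b\}}$ the map is the non-zero product recalled above.
\end{proof}

\section{A key construction from Drinfeld space}\label{s:local}

\subsection{The spaces $\DD_m$}
Let $m\geq2$. The Drinfeld space $\HH_m$ parametrizes injective $\Q_p$-linear maps $z:\Q_p^m\to\mathbb C_p$ up to scaling. Let $A_m$ be the dual of its de Rham complex, placed in degrees $0,\dots,m-1$:
\[
A_m^q=\Omega^{m-1-q}(\HH_m)'\otimes_{\Q_p}E,\qquad\omega_m:=A_m^0 .
\]
It is a complex in $\mathcal C_m$ \cite{Or08,BQ24}. Its cohomology in degree $q$ is $v_{[1,q]}$ \cite{SS91}. In particular $\St_m\subset\omega_m$, and $\omega_m/\St_m$ has no smooth constituent \cite{ST02}.

We use the following result. It is the dual form of the construction of the complex $\widetilde\Omega^\bullet$ in \cite[\S1.2 and \S5]{BQ24}.

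\begin{theo}[Breuil--Qian]\label{t:BQ}
There is a complex $\widetilde A_m$ of representations of $\oG_m$ in $\mathcal C_m$, in degrees $0,\dots,m-1$, with a morphism $A_m\to\widetilde A_m$ which is injective in degree $0$, such that $\St_m\to\widetilde A_m$ is a quasi-isomorphism. The smooth constituents of $W_m:=\widetilde A^0_m/\omega_m$ are the $v_{\{b\}}$ for $1\leq b<m$. The others are the representations $C_{(1,j,j')}=\mathcal F^{G_m}_P(M_j,\pi_{j,j'})$ for $1\leq j<j'\leq m$. Here $P$ has Levi factor $G_j\times G_{m-j}$, the simple module $M_j$ is indexed by $s_j\cdots s_1$, and the center of $G_j$ acts on $\pi_{j,j'}$ by $|\det|^{j-j'}$.
\end{theo}

From the list of constituents we retain only that $W_m$ is elementary. We fix $\widetilde A_m$ once and for all, and put
\[
\EE_m:=H^{m-1}(A_m),\qquad\DD_m:=\Hom_E(\EE_m,E).
\]
By \eqref{e:sm}, the canonical truncations of $A_m$ filter $\EE_m$ with the $m$ graded lines $H^{m-1-q}(v_{[1,q]})$. The first of these is $Eu$.

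\begin{lemm}\label{l:omega}
The projection $A_m\to\omega_m$ induces an isomorphism $\EE_m\cong H^{m-1}(\omega_m)$. The connecting map $\delta:H^{m-2}(W_m)\to\EE_m$ of $\widetilde A^0_m$ satisfies $\EE_m=Eu+\mathrm{im}(\delta)$.
\end{lemm}
\begin{proof}
Put $d=m-1$. For the first assertion it suffices to show that $H^j(A^q_m)=0$ for $j<d+q$. The differentials computing $H^\bullet(\g,A^q_m)$ are maps of admissible representations, hence are strict. So this cohomology is dual to $H_\bullet(\g,\Omega^{d-q}(\HH_m))$.

Let $\mathcal T$ be the tangent bundle, so that $\Omega^{d-q}=\Omega^d\otimes\wedge^q\mathcal T$. The map $\g\otimes\mathcal O\to\mathcal T$ is onto, and the fibers of its kernel are parabolic subalgebras $\mathfrak p$. Filtering the Chevalley--Eilenberg complex by this kernel gives the Hochschild--Serre spectral sequence
\[
H^{d-a}_{\dR}(\HH_m)\otimes H_b(\mathfrak p,\wedge^q(\g/\mathfrak p))\Longrightarrow H_{a+b}(\g,\Omega^{d-q}(\HH_m)).
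\]
The coefficient system is constant and carries the trivial group action, because a connected algebraic group acts trivially on the homology of its Lie algebra. The second factor vanishes for $b<q$, as one sees from the weights of the center of a Levi factor of $\mathfrak p$. Thus the constituents of $H^j(\g,A^q_m)$ are among the $v_{[1,a]}$ with $a\leq j-q$. Their smooth cohomology lies in degree $d-a$. Now \eqref{e:vE} gives the required vanishing.

The map $A_m\to\omega_m\to\widetilde A_m^0$ factors through $\widetilde A_m\simeq\St_m$. So $\EE_m$ and $Eu$ have the same image in $H^{m-1}(\widetilde A^0_m)$. This is the second assertion.
\end{proof}

Let $2\leq m\leq n$ and $k=n-m$. Let $P\subset G_n$ be the standard parabolic subgroup with Levi factor $G_k\times G_m$. Restricting $z$ to the last $m$ coordinates gives a $P$-equivariant map $\HH_n\to\HH_m$. The dual of the pull-back of forms is a morphism of complexes
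\begin{equation}\label{e:r}
r:A_n\longrightarrow\Ind_P^{G_n}(1\boxtimes A_m)[-k].
\end{equation}
For a representation or complex $X$ of $\oG_m$, inflation and Shapiro's lemma give a map
\[
\mathrm{sh}:H^j(X)\to H^j(\Ind_P^{G_n}(1\boxtimes X)).
\]

\begin{lemm}\label{l:res}
The map $\mathrm{sh}$ is bijective for $X=A_m$ and $j=m-1$. The map $\mathrm{sh}^{-1}r_*:\EE_n\to\EE_m$ is onto, with kernel $H^{n-1}(\tau_{<k}A_n)$.
\end{lemm}
\begin{proof}
We may assume $k>0$. The kernel of $P/\Q_p^\times\to\oG_m$ has the cohomology of $G_k$, with trivial action of $\oG_m$. Since $H^j(A_m)=0$ for $j<m-1$, Hochschild--Serre gives the first claim. The same applies to each cohomology object of $A_m$, in its lowest degree.

Let $q\leq m-1$. The form $\bigwedge_{a=1}^q d\log(z_{n-a}/z_n)$ comes from $\HH_m$. It is not exact on $\HH_n$, since it is not exact on the polyannulus above the standard open chamber. So $r$ induces a non-zero map
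\[
v_{[1,n-1-q]}\to i_P^{G_n}(1\boxtimes v_{[1,m-1-q]}).
\]
Its cokernel is $v_{[1,n-1-q]\setminus\{k\}}$, whose cohomology begins in degree $q+1$. So it is an isomorphism on $H^q$. Hence $\mathrm{sh}^{-1}r_*$ matches the last $m$ graded lines of $\EE_n$ with those of $\EE_m$. It kills $H^{n-1}(\tau_{<k}A_n)$ because $r$ vanishes in degrees less than $k$.
\end{proof}

By duality we regard $\DD_m$ as a subspace of $\DD_n$.

\subsection{The representations}\label{ss:rep}
Let $e\in\DD_m$. Let $\omega_e$ be the push-out of $\St_m\subset\omega_m$ along multiplication by $e(u)$ on $\St_m$. It comes with maps $\iota:\omega_m\to\omega_e$ and $\jmath:\St_m\hookrightarrow\omega_e$ such that $\iota|_{\St_m}=e(u)\jmath$. By Lemma~\ref{l:elem}, a unique class $c_e\in\Ext^1(W_m,\St_m)$ has connecting map $y\mapsto e(\delta y)u$. We define
\[
0\to\omega_e\to\Sigma_m(e)\to W_m\to0
\]
to be the extension with class $\iota_*[\widetilde A^0_m]-\jmath_*c_e$. Multiplying $e$ by an element of $E^\times$ does not change its isomorphism class. The connecting map $H^{m-2}(W_m)\to H^{m-1}(\omega_e)$ has image
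\begin{equation}\label{e:im}
\{\iota_*x-e(x)\,\jmath_*u\ :\ x\in\EE_m\}.
\end{equation}
Indeed, by construction it sends $y$ to this expression with $x=\delta y$. The expression vanishes for $x=u$, and Lemma~\ref{l:omega} applies. We put $\Sigma_n(\lambda,e)=T_\lambda\Sigma_n(e)$.

Now let $\underline e=(e_2,\dots,e_n)$ with $0\neq e_m\in\DD_m$. For $m<n$, the representation $i_P^{G_n}(\St_k\boxtimes\St_m)$ has socle $v_{\{k\}}$ and quotient $\St_n$. So each of
\[
\Sigma^{(m)}:=\Ind_P^{G_n}\big(\St_k\boxtimes\Sigma_m(e_m)\big)/v_{\{k\}}\quad(2\leq m<n),\qquad\Sigma^{(n)}:=\Sigma_n(e_n)
\]
contains $\St_n$. Their other smooth constituents are of the form $v_{\{k+b\}}$ or $v_{\{k,k+b\}}$. Let $\Sigma^\sharp(\underline e)$ be the amalgamated sum of the $\Sigma^{(m)}$ over $\St_n$. Let $\Sigma(\underline e)$ be its quotient by the largest subrepresentation in which $\St_n$ does not occur. Then $\Sigma(\underline e)\in\mathcal C_n$ has socle $\St_n$, and $\St_n$ occurs once. The vectors $\underline e$ attached to $\uL$ will be specified in \eqref{e:def}.

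\section{Computations of arithmetic cohomology}\label{s:arith}

From now on $\rho$ satisfies (i)--(iii). Put $\m=\m_\rho$ and $L=\oL(\lambda)\otimes\eta$. The restriction maps in our theorems commute with Hecke operators, change of level and extension of scalars. We may therefore enlarge $E$, shrink $U^p$, and omit finitely many places from $\mathbb T$. We assume that $U^p=K^p\cap G(\A^{\infty,p})$ for a neat level $K^p$ of the similitude group $\widetilde G$ of $G$.

For $V\in\mathcal C_n$, or a bounded complex, put
\[
\FF^j(V):=H^j\big(G(\Q),\ \mathrm{Map}(G(\A^{\infty,p})/U^p,\,(T_\lambda V\otimes\eta)')\big)_{\m},\qquad M:=\FF^{n-1}(1).
\]
Before localization this is a finite sum of cohomology groups of cocompact lattices in $G_n$. It vanishes for $j>n$ if $V\in\mathcal C_n$, and for $j=0$ it is $\Hom_{G_n}(T_\lambda V\otimes\eta,\widehat S(U^p,E)^{\an})$.

There is a natural pairing $V\times(T_\lambda V\otimes\eta)'\to L'$. For $V$ with trivial central character, restriction to $G(\Q)$ and cup product therefore give
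\[
\langle\ ,\ \rangle:H^j(V)\times\FF^{n-1-j}(V)\longrightarrow M.
\]
This pairing is natural in $V$ and compatible, up to sign, with connecting maps.

\begin{lemm}\label{l:Fsm}
We have $\FF^j(v_I)=0$ for $j<|I|$. Pairing with a generator of $H^{d_I}(v_I)$ is an isomorphism $\FF^{|I|}(v_I)\cong M$. The space $M$ is non-zero, finite dimensional, and killed by $\m$.
\end{lemm}
\begin{proof}
The smooth representation $\mathcal A=\Hom_{\mathfrak{gl}_n}(L,\widehat S(U^p,E)^{\an})$ is a twist of a space of classical automorphic forms. It is semisimple over $\mathbb T[G_n]$, and $\mathcal A_\m$ is a non-zero finite multiple of $\St_n$. Shapiro's lemma gives $\FF^j(v_I)=\Ext^j_{\sm,G_n}(v_I,\mathcal A_\m)$, and the pairing is the Yoneda product. We conclude by the results of Orlik and Dat recalled in Section~\ref{s:prelim}.
\end{proof}

\begin{lemm}\label{l:acyc}
The functor $\FF^\bullet$ kills negligible objects. Under \textup{(iv)} it kills every object with no smooth constituent. For all $V\in\mathcal C_n$ we have $\FF^0(V)[\m]=\Hom_{G_n}(T_\lambda V\otimes\eta,\Pi(\rho))$.
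\end{lemm}
\begin{proof}
Let $V=I(\sigma\cdot0,\chi)$. Kohlhaase and Schraen resolve a locally analytic principal series by a Koszul complex on a representation compactly induced from the Iwahori subgroup; see \cite{KS12} and \cite{Ta}. Hence, before localization, $\FF^\bullet(V)$ is computed by the Koszul complex of commuting operators $U_i-a_i$ on a Banach space of overconvergent forms. Here $a_i\in E^\times$ and the product of the $U_i$ is compact. By Riesz theory we may replace the Banach space by a finite dimensional $\mathbb T$-stable subspace.

So the cohomology is finite dimensional. Since every simple object embeds in a principal series, descending induction on the degree gives the same for all of $\mathcal C_n$. This proves the last assertion. It also follows that if $\FF^\bullet(V)\neq0$, then $\FF^0(V)[\m]\neq0$.

Suppose this is the case. We then have a non-zero map $I(\sigma\cdot\lambda,\chi)\otimes\eta\to\Pi(\rho)$. It is non-zero on the locally polynomial functions supported in the open cell, since these generate the source. They form the tensor product of a dual Verma module with a space of smooth functions. Take the first step of a composition series of that module on which the map is non-zero. It produces an eigenvector in Emerton's Jacquet module of $\Pi(\rho)$. Up to the modulus character and $\eta$, its character is $\mu\chi$, where $\mu\in S_n\cdot\lambda$ and $\mu\leq\sigma\cdot\lambda$.

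The rest is the usual argument excluding companion points; compare \cite[Prop.~6.3.4]{Bre19} and \cite{Di19}. Let $(\delta_1,\dots,\delta_n)$ be the parameter of this point of the eigenvariety. The weight of $\delta_i$ is $\mu_i+n-i$, and its smooth part is $\chi_i$ times that of the classical point. Classical points are dense. So \cite[Thm.~6.3.13]{KPX14} gives a triangulation of $D_{\rm rig}(\rho_p)$ whose parameters equal the $\delta_i$ up to algebraic characters. By (iii) there is only one triangulation. Hence $\chi=1$.

By semicontinuity, the rank one module with parameter $\delta_1\cdots\delta_i$ embeds in $\wedge^iD_{\rm rig}(\rho_p)$. Its smooth part forces it into the determinant of the $i$-th step of the triangulation. Under (iv) this determinant has weight $k_1+\dots+k_i$, so $\delta_1\cdots\delta_i$ has at least that weight. The weights of the $\delta_i$ are a permutation of the $k_i$. Hence $\mu=\lambda$ and $\sigma=1$. Now apply Lemma~\ref{l:dev}.
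\end{proof}

We transfer the pairing to $G_m$. For $X\in\mathcal C_m$ put
\[
\FF^j_m(X)=\FF^j(\Ind_P^{G_n}(\St_k\boxtimes X)),
\]
so that $\FF_n=\FF$. For $k>0$ let $\nu=u_k\cup(\val\circ\det)\in\Ext^k_{\sm,G_k}(1,\St_k)$. It is represented by a finite length Yoneda extension: splice the contragredient of the Tits complex with the extension given by $\val\circ\det$. Tensoring with $X$ and inducing gives natural maps
\[
\nu^*:\FF_m^j(X)\to\FF^{j+k}(\Ind_P^{G_n}(1\boxtimes X)).
\]
For $x\in H^j(X)$ and $f\in\FF_m^{m-1-j}(X)$ we set $\langle x,f\rangle=\langle\mathrm{sh}(x),\nu^*f\rangle\in M$.

\begin{lemm}\label{l:levi}
Assume \textup{(iv)}. Then $\FF_m^\bullet$ kills objects with no smooth constituent. For $J\subset[1,m-1]$ we have $\FF^j_m(v_J)=0$ if $j<|J|$, and pairing with a generator $x$ of $H^{m-1-|J|}(v_J)$ is an isomorphism $\FF_m^{|J|}(v_J)\cong M$.
\end{lemm}
\begin{proof}
We may assume $k>0$. The first claim follows from Lemma~\ref{l:acyc}. That lemma also gives $\FF_m^\bullet(v_J)=\FF^\bullet(\pi)$, where $\pi=i_P^{G_n}(\St_k\boxtimes v_J)$. With $J'=k+J$ there is an exact sequence
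\[
0\to v_{J'\cup\{k\}}\to\pi\to v_{J'}\to0.
\]
Thus $\FF^j(v_{J'})\cong\FF^j(\pi)$ for $j\leq|J|$.

Put $a=n-1-|J|$. By Lemma~\ref{l:Fsm} it remains to see that $\nu\cup x\in H^a_{\sm}(G_n,\pi)$ has non-zero image in $H^a_{\sm}(G_n,v_{J'})$. By Frobenius reciprocity, $H^a_{\sm}(G_n,\pi)$ has the basis
\[
u_k\cup x\cup(\val\circ{\det}_k),\qquad u_k\cup x\cup(\val\circ{\det}_m).
\]
The line $H^a_{\sm}(G_n,v_{J'\cup\{k\}})$ consists of products with $\val\circ\det_n$. Its image therefore lies in the span of the sum of the two basis vectors. The class $\nu\cup x$ is the first basis vector up to sign, so it is not in this image.
\end{proof}

By Lemma~\ref{l:omega} the pairing defines a map $\phi_m:\FF_m^0(\omega_m)\to\DD_m\otimes M$.

\begin{prop}\label{p:crit}
Assume that $m=n$ or that \textup{(iv)} holds. For $e\in\DD_m$, restriction along $\jmath$ and $\iota$ gives an isomorphism
\[
\FF_m^0(\Sigma_m(e))\cong\{(f_0,f)\in\FF_m^0(\St_m)\times\FF_m^0(\omega_m)\ :\ \phi_m(f)=e\otimes\langle u,f_0\rangle\}.
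\]
\end{prop}
\begin{proof}
For elementary $W$ we claim that $\FF^0_m(W)=0$, and that the pairing embeds $\FF^1_m(W)$ in $\Hom_E(H^{m-2}(W),M)$. For simple $W$ this follows from the three preceding lemmas. The general case follows by induction on the length, because $H^{m-2}$ is exact.

So $\FF^0_m(\Sigma_m(e))$ is the kernel of $\FF^0_m(\omega_e)\to\FF_m^1(W_m)$, and this kernel is the annihilator of \eqref{e:im}. An element of $\FF_m^0(\omega_e)$ is a pair $(f_0,f)$ with $f|_{\St_m}=e(u)f_0$. It annihilates \eqref{e:im} exactly when $\langle x,f\rangle=e(x)\langle u,f_0\rangle$ for all $x\in\EE_m$. For $x=u$ this equation already implies $f|_{\St_m}=e(u)f_0$.
\end{proof}

\section{Computation of the Hodge filtration}\label{s:hodge}

\subsection{A Hyodo--Kato structure on $\DD_n$}
Put $C=\mathbb C_p$ and fix $E\subset C$. Let $\mathfrak s$ be the Lie algebra with basis $h,N$ and $[h,N]=-N$. A finite dimensional $(\varphi,N)$-module gives an $\mathfrak s$-module over $C$, with $h$ acting on each isoclinic part by its slope.

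We use Hyodo--Kato theory, normalized by the uniformizer $p$, in the following form; see \cite{CN} and, for the monoidal formulation, \cite{BGV}.
\begin{itemize}
\item On smooth dagger varieties over $C$, the functor $R\Gamma_{\dR}$ lifts to a functor with values in the derived $\infty$-category of $\mathfrak s$-modules. The lift is compatible with cup products, \'etale descent and Galois conjugation.
\item For a proper smooth variety defined over a finite extension of $\Q_p$, the filtered $\mathfrak s$-module $H^j_{\dR}$ is functorially the one attached to $D_{\rm pst}(H^j_{\text{\'et}})$.
\end{itemize}
In the first item, one applies the Hyodo--Kato isomorphism to quasi-compact varieties, whose cohomology is finite dimensional, and then passes to limits.

We want to apply this to $A_n$. Let $U$ run over the affinoid subdomains of $\HH_n$, with their overconvergent structure. Their de Rham complexes have closed differentials and finite dimensional cohomology \cite{GK}. Therefore
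\[
A_n\otimes_EC\,[n-1]\simeq\varinjlim_U R\Gamma_{\dR}(U_C)^\vee .
\]
So $A_n\otimes_E C$ acquires an action of $\mathfrak s$, compatible with its pairing with $R\Gamma_{\dR}(\HH_{n,C})$. Functoriality gives equivariance only for $G_n$ as an abstract group, whereas $\EE_n$ is defined by analytic cochains. The next lemma bridges this gap.

Let $k'\subset\Q_p$ be a number field. Let $c$ be a multiple of $p$ with at least $n+2$ other prime factors. Put $\Lambda=\SL_n(\mathcal O_{k'}[1/c])$.

\begin{lemm}\label{l:BFG}
Restriction is an isomorphism $\EE_n\otimes_EC\cong H^{n-1}(\Lambda,A_n\otimes_EC)$. The same holds for the canonical truncations of $A_n$.
\end{lemm}
\begin{proof}
For $K\subset\SL_n(\Q_p)$ compact open, $\Lambda\cap K$ is a congruence $S$-arithmetic group, where $S$ contains at least $n+2$ finite places. Blasius, Franke and Grunewald \cite{BFG94} prove that
\[
H^b_{\rm cont}(\SL_n(k'\otimes\mathbb R),\mathbb C)\to H^b(\Lambda\cap K,\mathbb C)
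\]
is bijective for $b$ less than the sum of the ranks at those finite places. In particular this holds for $b\leq n$. So for $b\leq n$ the space $\mathcal H^b=H^b(\Lambda\cap K,C)$ is independent of $K$, and $\Lambda$ acts trivially on it. Moreover $\mathcal H^0=C$ and $\mathcal H^1=0$.

These groups are of type $FP_\infty$ \cite{BS76}. Hence $H^b(\Lambda\cap K,v)=v^K\otimes\mathcal H^b$ for every smooth representation $v$ over $C$. By strong approximation $\Lambda$ is dense in $\SL_n(\Q_p)$. Its action on the building therefore gives a spectral sequence converging to $H^{a+b}(\Lambda,v)$, with
\[
E_2^{a,b}=H^a_{\sm}(\SL_n(\Q_p),v)\otimes\mathcal H^b\qquad(b\leq n).
\]
Thus $H^j(v_I)\otimes C\cong H^j(\Lambda,v_I\otimes C)$ for $j\leq d_I+1$. Conclude by d\'evissage along the canonical filtration of $A_n$.
\end{proof}

The lemma makes $\EE_n\otimes C$, and hence $\DD_n\otimes C$, an $\mathfrak s$-module. Any two groups $\Lambda$ lie in a third, so this structure does not depend on $\Lambda$. It is Galois invariant, so it is defined over $\Q_p$. It depends only on $n$ and $p$. By Lemma~\ref{l:res} it preserves each $\DD_m$.

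\subsection{Uniformization}
Let $A_n^{\leq k}$ be the quotient complex $[A_n^0\to\dots\to A_n^k]$.

\begin{prop}\label{p:hodge}
Assume \textup{(i)--(iii)}. After adding a constant to $h$, there is an isomorphism of $\mathfrak s$-modules $\DD_n\cong D$, unique up to a scalar. The pairing gives an isomorphism
\[
\FF^0(A_n)\cong\DD_n\otimes M=D\otimes M.
\]
It sends the image of $\FF^0(A_n^{\leq k})$ into $\Fil^{n-1-k}\otimes M$. The map $\phi_n$ is an isomorphism from $\FF^0(\omega_n)$ onto $\Fil^{n-1}\otimes M$.
\end{prop}
\begin{proof}
\emph{Step 1: de Rham cohomology.} Let $G(\Q)$ act on $\Z$ through $\val\circ\det$, and put
\[
Y=G(\Q)\backslash\big(\HH_n\times\Z\times G(\A^{\infty,p})/U^p\big)=\coprod_\Gamma\Gamma\backslash\HH_n .
\]
The determinants of the elements of each $\Gamma$ are units of $F$. They are trivial by neatness. So the finitely many groups $\Gamma$ lie in a single group $\Lambda$ as above, with $k'=F$.

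Define $\FF_\circ$ like $\FF$, with $\Z\times G(\A^{\infty,p})/U^p$ in place of $G(\A^{\infty,p})/U^p$. If $t$ denotes translation by $1$, there is a long exact sequence
\begin{equation}\label{e:t}
\cdots\to\FF^j\to\FF_\circ^j\xrightarrow{\,t-1\,}\FF_\circ^j\to\cdots.
\end{equation}
The groups $\FF_\circ^\bullet(v_I)$ are smooth $\Ext$-groups for the subgroup $\{|\det|=1\}$ of $G_n$. They are concentrated in degree $|I|$, where they equal $\FF^{|I|}(v_I)$. Use Lemma~\ref{l:Fsm} along the canonical filtration of $A_n$. It shows that $\FF_\circ^\bullet(A_n)$ is concentrated in degree $0$, and that the pairing is an isomorphism
\begin{equation}\label{e:H}
H:=\FF^0_\circ(A_n)\xrightarrow{\sim}\DD_n\otimes M.
\end{equation}
In particular $t=1$ on $H$, and $\FF^0(A_n)=H$.

Up to a shift, $(T_\lambda A_n\otimes\eta)'$ is the BGG complex of $\Omega^\bullet(\HH_n)\otimes L'$. It is a direct summand with acyclic complement. Each of its $n$ terms lies in a single step of the Hodge grading, and these steps increase with the degree \cite{Sc92}. Since $\HH_n$ is Stein, we obtain
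\[
H=H^{n-1}_{\dR}(Y,L')_\m,
\]
and the images of the $\FF_\circ^0(A_n^{\leq k})$ form its Hodge filtration.

\emph{Step 2: a Shimura variety.} Let $\widetilde G'$ be the inner form of $\widetilde G$ which is isomorphic to $\widetilde G$ away from $p$ and $\infty$, has signature $(n-1,1)$ at $\infty$, and comes from a division algebra of invariant $\pm1/n$ at $p$. Let $X$ be its Shimura variety of level $K^p$ and maximal level at $p$. The uniformization theorem \cite[Thm.~6.50]{RZ96}, \cite{Va98} gives a Hecke equivariant isomorphism
\[
X_C^{\an}\cong\widetilde G(\Q)\backslash\big(\HH_{n,C}\times\Z^2\times\widetilde G(\A^{\infty,p})/K^p\big).
\]
Exchanging $w$ and $\overline w$ in the moduli problem replaces $\HH_n$ by its dual, and we choose the version that gives $\HH_n$. A positive rational similitude factor which is a unit at every prime equals $1$. So $Y_C$ is a union of components of $X_C^{\an}$.

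Let $\mathcal B\to X$ be the universal abelian scheme. On $\HH_{n,C}$ its first de Rham cohomology is constant, and is a sum of copies of the standard representation of $G$ and of its dual. The Hodge filtration is the tautological one. On $\{|\det|=1\}$ the representation $L'$ is algebraic. So our filtered coefficient system is cut out of the relative cohomology of a fiber power $\mathcal B^s$ by a projector. This projector is an $E$-linear combination of endomorphisms of $\mathcal B^s$, as in \cite[\S III.2]{HT01}. Let $\mathcal V$ be the corresponding \'etale local system.

Hodge--de Rham degeneration for $\mathcal B^s$ shows that $\FF^0_\circ(\omega_n)\to H$ is injective. By \eqref{e:t} we get $\FF^0(\omega_n)=\FF^0_\circ(\omega_n)$.

\emph{Step 3: the Galois action.} Decompose $H^{n-1}_{\text{\'et}}(X_{\overline F},\mathcal V)_\m$ under $\widetilde G(\A^\infty)$, and let $R$ be one of the multiplicity spaces. By Kottwitz \cite{Kot92} and Chebotarev, $R^{\rm ss}$ is a multiple of $\rho_1=\rho^\vee\otimes\psi$. Here $\psi$ comes from the central character, and the possible $\psi$ differ by characters of finite order. Whether $\rho$ or $\rho^\vee$ appears is a convention independent of $\lambda$. It is fixed by the Hodge numbers: in the BGG complex, as in $D$, the last two jumps differ by $k_1-k_2$.

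We recall the argument of Nekov\'a\v r (see \cite{FN19}) that $R$ is semisimple. Let $\mathbf H$ be the Zariski closure of the Galois image in $\GL(R)$. Let $\mathbf U$ be the kernel of its action on $\rho_1$, which is unipotent. By the congruence relation \cite{We00} and density, every $g\in\mathbf H$ is annihilated by the characteristic polynomial of $\rho_1(g)$. The group $\mathbf H/\mathbf U$ is reductive. By (iii) its Lie algebra contains a nilpotent element which is regular in $\mathfrak{gl}_n$. So its identity component contains a principal $\SL_2$, and therefore acts irreducibly and has elements with distinct eigenvalues. Hence the semisimple elements are dense in $\mathbf H^\circ$. It follows that a maximal torus has no non-zero fixed vector in $\mathrm{Lie}\,\mathbf U$. But each constituent of $\mathrm{Lie}\,\mathbf U$ occurs in $\mathrm{End}(\rho_1)$, so it has trivial central character and a non-zero weight zero space. Thus $\mathbf U=1$.

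Over a finite extension of $F$, the representation $H^{n-1}_{\text{\'et}}(Y_C,\mathcal V)_\m$ is therefore a multiple of a single $\rho^\vee\otimes\psi$. The comparison theorem for $\mathcal B^s$ gives an isomorphism of filtered $\mathfrak s$-modules
\begin{equation}\label{e:cst}
H\otimes_EC\cong(D\otimes_EC)^{\oplus\dim M},
\end{equation}
up to shifting $h$ and the filtration. In particular there are $n$ jumps, one for each term of the BGG complex. So the image of $\FF_\circ^0(A_n^{\leq k})$ corresponds to $\Fil^{n-1-k}$.

\emph{Step 4: comparison of the two $\mathfrak s$-structures.} Apply the projector of Step~2 to the de Rham complex of the pull-back of $\mathcal B^s$ to $\HH_{n,C}$. This gives a $\Gamma$-equivariant complex $Q$ of $\mathfrak s$-modules, with cohomology $H^q_{\dR}(\HH_{n,C})\otimes L'$ in degree $s+q$. Its lowest cohomology group is $L'_C$. Truncation and cup product give a $\Gamma$-equivariant quasi-isomorphism of $\mathfrak s$-modules
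\[
R\Gamma_{\dR}(\HH_{n,C})\otimes L'_C[-s]\xrightarrow{\sim}Q.
\]
The group $\Gamma$ is Zariski dense in $\SL_n$. By Schur's lemma, $N=0$ on $L'_C$ and $h$ is a scalar. This scalar is the same on all components of $Y$, since it is determined by the basic isocrystal.

By descent, the $\mathfrak s$-structure in \eqref{e:cst} is thus induced by that of $R\Gamma_{\dR}(\HH_{n,C})$, up to a shift of $h$. Now \eqref{e:H} is given by restriction from $\Lambda$ to $\Gamma$, followed by cup product for the $\mathfrak s$-invariant pairing of $A_n\otimes C$ with $R\Gamma_{\dR}(\HH_{n,C})$. So \eqref{e:H} is $\mathfrak s$-linear, where $N=0$ and $h$ is a scalar on $M$.

We have shown that $(\DD_n\otimes C)^{\oplus\dim M}\cong(D\otimes C)^{\oplus\dim M}$, up to a shift of $h$. The $\mathfrak s$-module $D$ has only scalar endomorphisms. By Krull--Schmidt, $\DD_n\cong D$, uniquely up to a scalar. Any isomorphism between the multiples is the tensor product of this one with a linear map of the multiplicity spaces. So \eqref{e:H} carries the Hodge filtration to $\Fil^\bullet\otimes M$. Steps 1--3 now give all the assertions.
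\end{proof}

For every $n$ and $p$ there exists some $\rho$ satisfying (i)--(iii). Indeed, $\St_n$ occurs in $\widehat S(U^p,E)$ for small $U^p$ by an Euler characteristic computation, and \cite{Sh14,Ca14} apply. So the purely local module $\DD_n$ has a basis $f_1,\dots,f_n$ of $h$-eigenvectors with $Nf_i=f_{i-1}$. We fix one. For every $\rho$, the isomorphism of Proposition~\ref{p:hodge} matches it with the basis of $D$, up to a common scalar. Since $\DD_m$ is $N$-stable of dimension $m$, it equals $\ker N^m$. We can now define
\begin{equation}\label{e:def}
\Sigma(\lambda,\uL):=T_\lambda\Sigma(\underline e),\qquad e_m=f_m+\sum_{i<m}\LL_{i,m}f_i\in\DD_m .
\end{equation}

\section{Local-global compatibility}\label{s:lg}

\begin{prop}\label{p:main}
Assume \textup{(i)--(iii)}, and assume that $m=n$ or that \textup{(iv)} holds. Let $\ell_m$ be the line $\Fil^{m-1}\cap\DD_m$, and let $0\neq e\in\DD_m$. If $e\in\ell_m$, restriction is an isomorphism $\FF^0_m(\Sigma_m(e))\cong\FF^0_m(\St_m)$. Otherwise $\FF^0_m(\Sigma_m(e))=0$.
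\end{prop}
\begin{proof}
The map $\langle u,-\rangle:\FF_m^0(\St_m)\to M$ is bijective. By Proposition~\ref{p:crit}, it suffices to show that $\phi_m$ is injective with image $\ell_m\otimes M$. For $m=n$ this is part of Proposition~\ref{p:hodge}.

Let $m<n$. By Lemma~\ref{l:levi} we have $\FF_m^0(\omega_m)\cong\FF^0_m(\St_m)\cong M$. So $\phi_m$ is injective, and its image has dimension $\dim M$. It remains to show that this image lies in $\Fil^{m-1}\otimes M$.

Composing \eqref{e:r} with $A_m\to\omega_m$ gives a morphism
\[
r':A_n\to\Ind_P^{G_n}(1\boxtimes\omega_m)[-k],
\]
which factors through $A_n^{\leq k}$. For $f\in\FF_m^0(\omega_m)$ put $\xi=r'^*\nu^*f\in\FF^0(A_n)$. By Proposition~\ref{p:hodge} we have $\xi\in\Fil^{m-1}\otimes M$. For $x\in\EE_n$, naturality gives, up to a sign independent of $x$,
\[
\langle x,\xi\rangle=\langle r'_*x,\nu^*f\rangle=\langle\mathrm{sh}^{-1}r_*x,f\rangle .
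\]
So $\xi=\pm\phi_m(f)$ in $\DD_n\otimes M$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Part (a) was shown in \S\ref{ss:rep}. Assume (i)--(iv). By Lemmas~\ref{l:Fsm} and~\ref{l:acyc}, $\FF^0$ kills $v_I$ for $I\neq\emptyset$, and it kills every non-smooth simple object. Hence $\FF^0(\Sigma^{(m)})=\FF^0_m(\Sigma_m(e_m))$, and this space embeds in $\FF^0(\St_n)=\FF_m^0(\St_m)$. For the same reason,
\[
\FF^0(\Sigma(\underline e))=\FF^0(\Sigma^\sharp(\underline e))=\bigcap_{m=2}^n\FF^0(\Sigma^{(m)})\subset\FF^0(\St_n).
\]
By Proposition~\ref{p:main}, the intersection is all of $\FF^0(\St_n)$ if $e_m\in\ell_m$ for every $m$, and is zero otherwise. The condition says exactly that $\uL=\uL(\rho_p)$. Finally, $\m$ kills $\FF^0(\St_n)$. By Lemma~\ref{l:acyc} these spaces are therefore the spaces of maps to $\Pi(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
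The first two assertions follow in the same way from Proposition~\ref{p:main} with $m=n$. They show that $\Pi(\rho)$ determines $\Fil^{n-1}$. Now replace $w$ by $\overline w$. This twists the action of $G_n$ by the outer automorphism, and replaces $\rho_p$ by a twist of its dual. So $\Pi(\rho)$ also determines the last step of the filtration of $D^\vee$, which is the annihilator of $\Fil^1$. The locally algebraic vectors determine $\lambda$ and $\alpha$. For $n\leq3$ these data determine $\rho_p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
We use the notation of \cite{Qi19}, translated to weight $0$. The groups $\Ext^j_{\GL_3(\Q_p),\lambda}(\oL(\lambda),T_\lambda V)$ of that paper are our $H^j(V)$; see \cite[\S3]{Schr11}.

The boundary value map \cite{ST02} embeds $\omega=\omega_3$ in $\St_3^{\an}$. Its constituents are $\St_3$, $C^2_{s_1,1}$ and $C^1_{s_2s_1,1}$. Let $\omega^*\subset\St_3^{\an}$ be its transform under the outer automorphism. Then $\omega\cap\omega^*=\St_3$. The three constituents of $\St_3^{\an}/(\omega+\omega^*)$ have $H^1=H^2=0$ \cite[\S4]{Qi19}. Since $H^3(\St_3)=0$, the space $H^2(\St_3^{\an})$ is the amalgamated sum of $H^2(\omega)$ and $H^2(\omega^*)$ over $Eu$.

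Apply Proposition~\ref{p:hodge} at $w$ and at $\overline w$. We get a linear form $\theta$ on $H^2(\St^{\an}_3)$ such that $\theta(u)=1$ and
\[
\langle x,f\rangle=\theta(x)\langle u,f\rangle\qquad\text{for all }f\in\FF^0(\St_3^{\an})=\FF^0(\St_3).
\]
Its two restrictions span the lines $\Fil^2$ and $(\Fil^1)^\perp$. So $\theta$ and $\uL(\rho_p)$ determine each other.

We extend $f\neq0$ from $\St_3^{\an}$ to $\Sigma^{\min,+}$ one constituent at a time. Each step is unique when it is possible, since $\FF^0$ kills the constituents being added. The functor $\FF^1$ kills the non-smooth constituents and the trivial representation, so these give no obstruction. There remain two copies of each of $v_{\{1\}}$ and $v_{\{2\}}$. By Lemma~\ref{l:Fsm}, the obstruction at such a copy vanishes exactly when the map constructed so far annihilates the image of $H^1(v_{\{i\}})$ under the connecting map.

By the definitions in \cite[\S2.4 and \S6]{Qi19}, these images are as follows. For the first copy of $v_{\{i\}}$, the image is spanned by $y_i-\LL_iy_i'$. Here $y_i,y_i'\in H^2(\St_3^{\an})$ come from $b_{i,\log_0}$ and $b_{i,\val_p}$, and $y'_i\in E^\times u$. For the second copies, it is spanned by the image of
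\[
y=\iota_1(D_0)+\LL_3\,\kappa(b_{1,\val_p}\wedge b_{2,\val_p}),
\]
where $\kappa(b_{1,\val_p}\wedge b_{2,\val_p})\in E^\times u$. So $f$ extends if and only if
\[
\theta(y_1-\LL_1y_1')=\theta(y_2-\LL_2y_2')=\theta(y)=0 .
\]
These equations have a unique solution $(\LL_1,\LL_2,\LL_3)$. It depends only on $\theta$, and not on $f$.

Conversely, for this triple $\theta$ factors through $H^2(\Sigma(0,\LL_1,\LL_2))$. That space has the basis $u,y$ \cite[\S2.4]{Qi19}, and $\theta(u)=1$, $\theta(y)=0$. Hence the triple determines $\theta$.
\end{proof}

\end{document}
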